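\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{framed}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
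\DeclareMathOperator{\supp}{supp}

\title{Experimental Design and Sparsification Beyond Least Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the exchange method of experimental design, when it is run on a suitable volume, gives rounding and sparsification theorems well outside the setting of quadratic forms.
\begin{itemize}
\item The Batson--Spielman--Srivastava theorem holds, with the same constants, for sums of arbitrary seminorms in dimension $d$: some $d/\eta^2$ reweighted terms approximate the sum within factors $(1\pm\eta)^2$. The same is true for linear codes over any field. In these settings, every fractional design of size $b$ is dominated by a zero-one design of size at most $(\sqrt b+\sqrt d)^2$.
\item A second argument shows that, for every $0<p<2$, each $d$-dimensional subspace of $L_p$ embeds with distortion $1+\eps$ into $\ell_p^N$ with $N=O_p(d/\eps^2)$.
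\item For quadratic forms the exchange method runs in polynomial time. This gives combinatorial algorithms for E-design and A-design without repetition and without any condition number assumption, solving an open problem of Lau and Zhou.
\end{itemize}
\end{abstract}

\section{Introduction}

A design problem consists of nonnegative functions $f_1,\ldots,f_n$ on a $d$-dimensional space. The term $f_i(u)$ measures how strongly experiment $i$ responds when the unknown parameter changes by $u$. One wants to keep a few experiments that respond adequately to every $u$. We consider four kinds of terms.
\begin{itemize}
\setlength\itemsep{0pt}
\item Quadratic terms: $f_i(u)=u^\top A_iu$ with $A_i\succeq0$. Least squares regression has $A_i=v_iv_i^\top$.
\item Seminorm terms: $f_i$ is any seminorm on $\R^d$. Examples come from $\ell_1$ regression and hypergraph cuts.
\item Hamming terms: $f_i(u)=\rho_i\cdot\one[\inner{v_i}{u}\ne0]$, where $\rho_i>0$ and $u,v_i\in\F^d$ for a field $\F$. Their sum is the weight function of a linear code.
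\item $\ell_p$ terms: $f_i(u)=|\inner{v_i}{u}|^p$ on $\R^d$, for a fixed $0<p<2$.
\end{itemize}
There are two basic tasks. In \emph{sparsification}, one may reweight the chosen terms, and their sum must approximate $\sum_if_i$ from both sides. In \emph{rounding}, a fractional design $x\in[0,1]^n$ is given, and one must choose a small set $S$ with $\sum_{i\in S}f_i\ge\sum_ix_if_i$.

For quadratic terms both tasks can be done with $O(d/\eps^2)$ terms at relative error $\eps$~\cite{BSS12,AZLSW21}. Rounding is the main tool for the classical problems of choosing $b$ vectors so that $Z_S=\sum_{i\in S}v_iv_i^\top$ maximizes $\lambda_{\min}(Z_S)$ (E-design) or minimizes $\tr(Z_S^{-1})$ (A-design). Lau and Zhou~\cite{LZ20b} showed that local search accounts for the known guarantees for these problems. Their algorithms need either a convex program or a well-conditioned optimum, and they asked for fully combinatorial algorithms in general.

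This paper identifies a condition under which local search succeeds. The condition does not involve matrices.

\subsection{Our Results}

We first state the sparsification and rounding theorems, then the algorithms, and then some consequences. Inequalities between functions are pointwise.

\subsubsection{Sparsification and Rounding}

\begin{restatable}{theorem}{Sparse}\label{t:sparse}
Let $f_1,\ldots,f_n$ be terms in dimension $d$ that are all seminorm terms, all Hamming terms, or all quadratic terms. For every $\eta\in(0,1)$ there is $w\in\R^n_+$ with at most $d/\eta^2$ nonzero entries such that
\[
(1-\eta)^2\sum_{i=1}^nf_i\ \le\ \sum_{i=1}^nw_if_i\ \le\ (1+\eta)^2\sum_{i=1}^nf_i .
\]
\end{restatable}

The rank-one quadratic case is the theorem of Batson, Spielman and Srivastava~\cite{BSS12}. Taking $\eta=\eps/2$ and dividing $w$ by $1+\eta^2$ gives a $(1\pm\eps)$-approximation with at most $4d/\eps^2$ terms. This order is necessary even for graph cuts~\cite{ACK16}. The theorem also applies to budgets arbitrarily close to $d$.

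For the remaining kind of terms we obtain the same order, with an unspecified constant.

\begin{restatable}{theorem}{Lp}\label{t:lp}
There is an absolute constant $C$ with the following property. For all $p\in(0,2)$, $\eps\in(0,1)$ and $v_1,\ldots,v_n\in\R^d$, there is $w\in\R^n_+$ with at most $Cd/(p\eps)^2$ nonzero entries such that, for every $u\in\R^d$,
\[
(1-\eps)\sum_{i=1}^n|\inner{v_i}{u}|^p\ \le\ \sum_{i=1}^nw_i|\inner{v_i}{u}|^p\ \le\ (1+\eps)\sum_{i=1}^n|\inner{v_i}{u}|^p .
\]
\end{restatable}

The next theorem rounds a fractional design without weights or repetitions.

\begin{restatable}{theorem}{Round}\label{t:round}
Let $f_1,\ldots,f_n$ be as in Theorem~\ref{t:sparse}. For every $x\in[0,1]^n$ and every cost vector $c\in\R^n_+$ there is $S\subseteq[n]$ with
\[
\sum_{i\in S}f_i\ \ge\ \sum_{i=1}^nx_if_i
\qquad\text{and}\qquad
c(S)\le\Big(\sqrt{\inner cx}+\sqrt{d\norm c_\infty}\Big)^2 .
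\]
\end{restatable}

Suppose $\sum_ix_i\le b$ and $b>d$. Applying the theorem to $(1-\sqrt{d/b})^2x$ gives at most $b$ experiments that retain a $(1-\sqrt{d/b})^2$ fraction of the fractional design in every direction. Theorems~\ref{t:sparse} and~\ref{t:round} also hold, up to translations, for Minkowski sums of arbitrary compact convex sets (Remark~\ref{r:minkowski}).

These three theorems are existence results. We do not give polynomial time algorithms for non-quadratic terms, and we do not claim that the constants are best possible for them. The natural common extension of seminorm terms and quadratic terms fails: sums of \emph{squared} seminorms can require $\Omega(d\log d)$ terms (Proposition~\ref{p:bad}).

\subsubsection{Combinatorial Algorithms}

The following two theorems solve the open problem in~\cite{LZ20b}. In both, $v_1,\ldots,v_n$ are rational vectors spanning $\R^d$, and each may be chosen at most once. A \emph{fractional solution} is a matrix $X=\sum_ix_iv_iv_i^\top\succ0$ with $x\in[0,1]^n$ and $\sum_ix_i\le b$. The algorithms never compute one.

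\begin{restatable}{theorem}{CombE}\label{t:E}
For every integer $b\ge d$, a deterministic polynomial time local search algorithm finds a set $S$ with $|S|\le b$ such that every fractional solution $X$ satisfies
\[
\lambda_{\min}(Z_S)\ge\Big(1-\sqrt{\tfrac{d}{b+1}}\Big)^2\lambda_{\min}(X).
\]
\end{restatable}

\begin{restatable}{theorem}{CombA}\label{t:A}
For every integer $b>4d+2$, a deterministic polynomial time local search algorithm finds a set $S$ with $|S|\le b$ such that every fractional solution $X$ satisfies
\[
\tr(Z_S^{-1})\le\frac{b}{b-4d-2}\,\tr(X^{-1}).
\]
\end{restatable}

So relative error $\eps$ is reached at $b\ge4d/\eps^2$ for E-design, and at $b\ge(4d+2)(1+1/\eps)$ for A-design. Both orders match the integrality gaps in~\cite{NST19}.

\subsubsection{Some Applications}

{\bf Subspaces of $L_p$:}
A classical question asks for the smallest $N$ such that every $d$-dimensional subspace of $L_p$ is close to a subspace of $\ell_p^N$.

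\begin{restatable}{corollary}{Embed}\label{c:embed}
For $0<p<2$, every $d$-dimensional subspace of real $L_p$ embeds into $\ell_p^N$ with distortion $1+\eps$, for some $N=O_p(d/\eps^2)$. If $p=1$, then for every integer $b>d$ it embeds into $\ell_1^b$ with distortion at most $\big(\frac{\sqrt b+\sqrt d}{\sqrt b-\sqrt d}\big)^2$.
\end{restatable}

For $p=1$ and $b=\lceil(1+\delta)d\rceil$ with $\delta\le1$, the distortion is $O(\delta^{-2})$. Embeddings in this range were obtained for Euclidean space by Kashin~\cite{Kas77}, and for subspaces of $L_r$ with $1<r<2$ by Johnson and Schechtman~\cite{JS03}.

\medskip
{\bf Hypergraph Cuts:}
A hyperedge $e$ of weight $\rho_e$ defines the seminorm $\rho_e\max_{s,t\in e}|u_s-u_t|$, whose value at an indicator vector is its contribution to that cut. Hence every weighted hypergraph on $d$ vertices has a $(1\pm\eps)$ cut sparsifier with at most $4d/\eps^2$ hyperedges. Theorem~\ref{t:round} rounds any fractional choice of hyperedges without decreasing any cut.

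\medskip
{\bf Network Design:}
Maximizing algebraic connectivity and minimizing total effective resistance on $d+1$ vertices are instances of E-design and A-design in dimension $d$~\cite{LZ20b}. Theorems~\ref{t:E} and~\ref{t:A} give combinatorial algorithms for them with no assumption on the optimal value.

\subsection{Techniques}

{\bf Local Search on a Volume:}
The analyses of Fedorov's exchange method for the determinant~\cite{Fed72,MSTX19,LZ20b} rest on two facts. Adding or removing a vector multiplies the determinant by $1\pm\tau$, where $\tau$ is its leverage score. The scores of the chosen vectors sum to $d$. We apply these facts to the \emph{surplus} of the design over its target, and we charge a fixed price for each chosen term. At a local optimum, chosen terms have large scores and the other terms have small scores. The sum rule then bounds the number of chosen terms.

Only the lower bound $1\pm\tau$ on the multiplicative change is needed, and this is convexity in one coordinate. The sum rule is Euler's identity. So the determinant can be replaced by any monotone function of the weights that is convex in each coordinate, is homogeneous of degree $d$, and vanishes unless the surplus is nonnegative.

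For a surplus $h$ made of seminorms, we use the volume of $\{y:\inner yu\le h(u)\text{ for all }u\}$. The reason for convexity is easy to see for a term $|\inner vu|$. If the body is $P$, then subtracting the term gives $(P+v)\cap(P-v)$, and adding it gives a superset of $(P+v)\cup(P-v)$. The two volumes average to at least $\vol P$. For Hamming terms, the dimension of a space of polynomials plays the role of the volume.

\medskip
{\bf Minimizers of a Random Potential:}
We do not know such a function for general $\ell_p$ terms. Instead, we prove that a Gaussian combination of these terms is nonnegative with probability $e^{-O_p(d)}$. At a global minimizer of a random sum of cosines, with a weak confining term added, all second differences are nonnegative. Averaging this inequality over dilations turns $1-\cos t$ into $|t|^p$, and the average converges exactly when $0<p<2$. A change of variables shows that moving the origin to the minimizer costs only a factor $e^{O(d)}$ in probability. Symmetrization and partial coloring then give Theorem~\ref{t:lp}.

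\subsection{Previous Work}

{\bf Quadratic terms:}
The theorem of~\cite{BSS12} was extended to higher rank in~\cite{CHS16}, and Saunderson~\cite{Sau25} studied the barrier method on other convex cones. The barrier functions of~\cite{BSS12} are logarithmic derivatives of the determinants that we maximize.

{\bf Seminorm and $\ell_p$ terms:}
After Bourgain, Lindenstrauss and Milman~\cite{BLM89}, Talagrand proved the bound $O(\eps^{-2}d\log d)$ for $p=1$~\cite{Tal90}. For fixed $\eps$, he obtained $O(d\log d\,(\log\log d)^2)$ when $1<p<2$~\cite{Tal95}; see~\cite{SZ01} for $p<1$. Bounds that are linear up to logarithms are known for hypergraph cuts~\cite{CKN20} and for all seminorms~\cite{JLLS23}.

The closest work is by Reis and Rothvoss~\cite{RR26}, who obtained $O(\eps^{-2}d\log(1/\eps))$ terms for $p=1$. The idea of sparsifying by tracking the volume of a zonotope as segments are added and subtracted is theirs. So is the plan, followed in our Section~\ref{s:lp}, of passing from a large set of one-sided perturbations to a partial coloring. Their method is not tied to segments, and we claim no priority for the order of growth in Theorem~\ref{t:sparse} taken alone. Partial coloring, however, leaves an unspecified constant and stops at a large multiple of $d$. The exchange argument gives the exact bound of~\cite{BSS12} at every budget, as well as Theorem~\ref{t:round}.

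{\bf Hamming terms:}
Khanna, Putterman and Sudan~\cite{KPS24} introduced code sparsification and proved a nearly linear bound. Basu, Kothari, Meka and Tudose~\cite{BKMT26} adapted~\cite{RR26} to Cayley graphs of finite abelian groups, which gives $O(d/\eps^2)$ for binary codes. Their terms are cosines on a finite group, and Lemma~\ref{l:angle} can be seen as a continuous counterpart of their estimate.

{\bf A-design and E-design:}
Convex programming gives relative error $\eps$ at $b=O(d/\eps^2)$ for E-design~\cite{AZLSW21}, and at essentially $b=O(d/\eps)$ for A-design~\cite{NST19,LZ20b}. Rounding with costs was studied in~\cite{LZ20a}. When repetitions are allowed, Lau, Wang and Zhou~\cite{LWZ24} reach the ratio $(1-\sqrt{(d-1)/b})^2$ for E-design by rounding with interlacing polynomials. The combinatorial A-design algorithm of Madan, Singh, Tantipongpipat and Xie~\cite{MSTX19} needs repetitions and a budget of order $d/\eps^4$. The combinatorial algorithms in~\cite{LZ20b} need an extra factor $\sqrt\kappa$ in the budget, where $\kappa$ is the condition number of an optimum.

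\section{Preliminaries}

This section collects the known results that we use. We write $e_i$ for a standard basis vector, $\one$ for the all-ones vector, $\one_S$ for the indicator vector of $S$, and $\omega\circ z$ for the entrywise product. The norm $\norm\cdot$ is Euclidean.

\subsection{Linear Algebra}

If $Z\succ0$, then $\det(Z\pm vv^\top)=(1\pm v^\top Z^{-1}v)\det Z$. Moreover, $Z-vv^\top\succ0$ if $v^\top Z^{-1}v<1$.

\begin{lemma}[{\cite[Section 2.5]{LZ20b}}]\label{l:ranktwo}
Let $Z\succ0$, $\ell=v^\top Z^{-1}v<\frac12$, $\ell'=v'^\top Z^{-1}v'$, and $Z'=Z-vv^\top+v'v'^\top$. Then
\[
\det Z'\ge(1-\ell)(1+\ell')\det Z,\qquad
\tr(Z'^{-1})\le\tr(Z^{-1})+\frac{v^\top Z^{-2}v}{1-2\ell}-\frac{v'^\top Z^{-2}v'}{1+2\ell'}.
\]
\end{lemma}

\subsection{Convex Geometry}

The support function of a compact convex set $K$ is $h_K(u)=\max_{y\in K}\inner yu$. Seminorms are exactly the support functions of origin-symmetric compact convex sets. For a continuous function $h$ on the unit sphere, its \emph{Wulff shape} is the compact convex set, possibly empty,
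\[
W(h)=\{y\in\R^d:\inner yu\le h(u)\text{ for all unit vectors }u\}.
\]

\begin{lemma}[{Aleksandrov; see~\cite[Lemma 7.5.3 and Section 5.1]{Sch14}}]\label{l:aleks}
Suppose $P=W(h)$ has positive volume, and let $K$ be compact and convex. Then $t\mapsto\vol W(h+th_K)$ is differentiable at $0$. Its derivative is $d$ times the mixed volume of $P,\ldots,P,K$, which is nondecreasing in $P$ under inclusion.
\end{lemma}

The lemma is usually stated for $h>0$. Subtracting a linear function from $h$ translates the Wulff shape, so the two forms are equivalent.

\begin{lemma}[Geometric Brascamp--Lieb inequality~\cite{Bal89}]\label{l:BL}
Let $a_i\in\R^d$ be unit vectors and $c_i>0$, with $\sum_ic_ia_ia_i^\top=I$. For every integrable $\psi\ge0$,
\[
\int_{\R^d}\prod_i\psi(\inner{a_i}{y})^{c_i}\,dy\le\Big(\int_\R\psi\Big)^d .
\]
\end{lemma}

\subsection{Gaussian Measure}

We write $\gamma_n$ for the standard Gaussian measure on $\R^n$, and $g$ for a vector with this law. We use three standard facts.
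\begin{itemize}
\setlength\itemsep{0pt}
\item[(G1)] If $\cQ$ is symmetric and convex, then $\Pr[\omega\circ g\in\cQ]$ is nonincreasing in each $\omega_i\ge0$~\cite{And55}.
\item[(G2)] Conditioned on a convex set of positive measure, $g$ has covariance at most $I$~\cite{BL76}.
\item[(G3)] Convolutions of log-concave densities are log-concave~\cite{BL76}. A log-concave density with covariance at most $\sigma^2I$ is at least $(2\pi e\sigma^2)^{-n/2}$ at its mean. Indeed, by Jensen's inequality this value is at least $e^{-\text{entropy}}$, and the Gaussian maximizes entropy for a given covariance.
\end{itemize}

\begin{theorem}[Partial coloring~\cite{RR23}]\label{t:partial}
There is an absolute constant $C_0$ such that, for every closed symmetric convex set $\cQ\subseteq\R^m$ with $\gamma_m(\cQ)\ge e^{-6m}$, some $s\in C_0\cQ\cap[-1,1]^m$ has at least $m/2$ entries equal to $\pm1$.
\end{theorem}

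\section{Local Search on a Volume}\label{s:volume}

In this section we prove Theorems~\ref{t:sparse} and~\ref{t:round}. Sections~\ref{ss:round} and~\ref{ss:sparse} analyze local optima for an abstract objective. Section~\ref{ss:three} constructs that objective for each kind of term, and Section~\ref{ss:main} puts the pieces together.

\begin{definition}
A \emph{$d$-volume} is a function $V:\R^n\to[0,\infty)$ such that
\begin{itemize}
\setlength\itemsep{0pt}
\item[(V1)] $V$ is convex and nondecreasing in each coordinate separately;
\item[(V2)] $V(tz)=t^dV(z)$ for all $t>0$;
\item[(V3)] $V(\one)>0$, and for each $i$ there is $t>0$ with $V(\one-te_i)=0$.
\end{itemize}
\end{definition}

In particular, $V(z)>0$ whenever all entries of $z$ are positive. The next lemma provides the substitute for leverage scores.

\begin{lemma}[Scores]\label{l:scores}
A $d$-volume $V$ is continuous. If $V(z)>0$, then there is $\tau\in\R^n_+$, called a vector of scores at $z$, with
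\[
\inner\tau z=d\qquad\text{and}\qquad V(z+te_i)\ge(1+t\tau_i)V(z)\quad\text{for all }i\in[n],\ t\in\R .
\]
\end{lemma}

\begin{proof}
By monotonicity, $V$ is bounded on every box. By convexity, it is then uniformly Lipschitz in each coordinate on any smaller box. So $V$ is locally Lipschitz, and by Rademacher's theorem there are points $z^k\to z$ at which it is differentiable. The gradients there are nonnegative and bounded. By (V2) and (V1),
\[
\inner{\nabla V(z^k)}{z^k}=dV(z^k),\qquad V(z^k+te_i)\ge V(z^k)+t\,\partial_iV(z^k).
\]
Take $\tau$ to be a subsequential limit of $\nabla V(z^k)/V(z)$.
\end{proof}

\subsection{Rounding}\label{ss:round}

\begin{proposition}\label{p:round}
Let $V$ be a $d$-volume, $x\in[0,1)^n$, $c\in[0,1]^n$ and $\eta\in(0,1)$. There is $S\subseteq[n]$ with
\[
V(\one_S-x)>0\qquad\text{and}\qquad c(S)\le\frac d\eta+\frac{\inner cx}{1-\eta}.
\]
\end{proposition}

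\begin{proof}
Consider the objective $V(\one_S-x)\prod_{i\in S}(1-\eta c_i)$, which is positive at $S=[n]$. Starting there, add or drop one element at a time as long as the objective increases. Let $S$ be the final set, and let $\tau$ be scores at $\one_S-x$.

Dropping $i\in S$ multiplies the objective by at least $(1-\tau_i)/(1-\eta c_i)$, so $\tau_i\ge\eta c_i$. Adding $j\notin S$ multiplies it by at least $(1+\tau_j)(1-\eta c_j)$, so $\tau_j\le\eta c_j/(1-\eta)$. Therefore
\[
d=\sum_{i\in S}(1-x_i)\tau_i-\sum_{j\notin S}x_j\tau_j
\ge\eta\,c(S)-\eta\sum_{i\in S}c_ix_i-\frac\eta{1-\eta}\sum_{j\notin S}c_jx_j
\ge\eta\,c(S)-\frac{\eta}{1-\eta}\inner cx.\qedhere
\]
\end{proof}

\subsection{Sparsification}\label{ss:sparse}

Fix a $d$-volume $V$ and $\eta\in(0,1)$. Let $\lambda_\pm=(1\pm\eta)^2$ and $\kappa=\frac{1+\eta}{1-\eta}$, so that $\lambda_+=\kappa^2\lambda_-$. We use one volume for each side of the approximation.

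\begin{framed}
\noindent{\bf Objective for Sparsification}

\smallskip\noindent
Over $w\in\R^n_+$, maximize
\[
\Phi(w)=V(w-\lambda_-\one)\cdot V(\lambda_+\one-w)\cdot(1-\eta^2)^{|\supp w|}.
\]
\end{framed}

We have $\Phi(\one)>0$. By (V1)--(V3), the second factor vanishes once any $w_i$ is large enough. Since $\Phi$ is upper semicontinuous, it attains a positive maximum. Fix a maximizer $w$, scores $\sigma$ at $w-\lambda_-\one$, and scores $\tau$ at $\lambda_+\one-w$.

We only use that changing a single weight does not help. If $w_i$ changes by $t$, then the product of the two volumes is multiplied by at least
\begin{equation}\label{e:factor}
(1+t\sigma_i)(1-t\tau_i),
\end{equation}
provided both factors are nonnegative.

\begin{lemma}[Loss]\label{l:loss}
If $w_i>0$, then $\sigma_i=\tau_i$ and $w_i\sigma_i\ge\eta$.
\end{lemma}

\begin{proof}
A small change $t$ of either sign preserves the support. So \eqref{e:factor} is at most $1$ near $t=0$, which forces $\sigma_i=\tau_i$. If $w_i\sigma_i<\eta$, then $t=-w_i$ removes $i$ from the support and multiplies $\Phi$ by at least $(1-w_i^2\sigma_i^2)/(1-\eta^2)>1$.
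\end{proof}

\begin{lemma}[Gain]\label{l:gain}
For every $j$, we have $\sigma_j\le\kappa\tau_j$.
\end{lemma}

\begin{proof}
Otherwise, choose $t>0$ with $t\sigma_j=\frac\eta{1-\eta}$. Then $t\tau_j<\frac\eta{1+\eta}$, so \eqref{e:factor} exceeds $\frac1{1-\eta^2}$. The support grows by at most one, so $\Phi$ increases.
\end{proof}

\begin{proposition}\label{p:sparse}
The vector $w$ satisfies $V(w-\lambda_-\one)>0$, $V(\lambda_+\one-w)>0$ and $|\supp w|\le d/\eta^2$.
\end{proposition}

\begin{proof}
Both volumes are positive because $\Phi(w)>0$. By Lemma~\ref{l:loss}, the numbers $\inner w\sigma$ and $\inner w\tau$ have a common value $s$, and $s\ge\eta|\supp w|$. The identities in Lemma~\ref{l:scores} read
\[
s-\lambda_-\inner\one\sigma=d,\qquad\lambda_+\inner\one\tau-s=d .
\]
Summing Lemma~\ref{l:gain} over $j$ gives $(s-d)/\lambda_-\le\kappa(s+d)/\lambda_+$, that is, $\kappa(s-d)\le s+d$. Hence $s\le\frac{\kappa+1}{\kappa-1}d=d/\eta$.
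\end{proof}

\subsection{Constructing the Volumes}\label{ss:three}

For $z\in\R^n$, write $f_z=\sum_iz_if_i$.

\begin{proposition}\label{p:three}
Let $f_1,\ldots,f_n$ be as in Theorem~\ref{t:sparse}, with no $f_i$ identically zero. For some $d'\le d$ there is a $d'$-volume $V$ such that $V(z)>0$ implies $f_z\ge0$.
\end{proposition}

The common zeros of the terms form a subspace, and the terms are well defined on the quotient. So we may assume that $f_\one(u)>0$ for $u\neq0$, and take $d'=d$. The second half of (V3) will be automatic, since $f_{\one-te_i}$ takes a negative value for large $t$. We treat the three kinds in turn.

\subsubsection{Seminorm Terms}\label{sss:norm}

Write $f_i=h_{K_i}$ and set
\[
V(z)=\vol W(f_z).
\]
Property (V2) is clear. Also $V$ is nondecreasing because $f_i\ge0$, and $V(\one)=\vol(\sum_iK_i)>0$.

For convexity, fix $z$ and $i$. Let $P_t=W(f_z+tf_i)$ and $I=\{t:\vol P_t>0\}$. The sets $P_t$ increase with $t$. An interior point of $P_t$ satisfies all the defining inequalities with uniform slack, so $I$ is open. Thus $I$ is empty, or $\R$, or of the form $(t_0,\infty)$.

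By Lemma~\ref{l:aleks}, $\vol P_t$ has a nondecreasing derivative on $I$. If $I=(t_0,\infty)$, then $P_{t_0}=\bigcap_{t>t_0}P_t$, so $\vol P_t\to0$ as $t\downarrow t_0$. In every case $\vol P_t$ is convex on $\R$.

Finally, if $V(z)>0$, take $y\in W(f_z)$. Since $f_z$ is even, $f_z(u)\ge|\inner yu|\ge0$.

\subsubsection{Quadratic Terms}

Let $A_z=\sum_iz_iA_i$. Set $V(z)=\det A_z$ if $A_z\succ0$, and $V(z)=0$ otherwise. Only (V1) needs proof. Suppose $A_z\succ0$, and let $\mu_k\ge0$ be the eigenvalues of $A_z^{-1/2}A_iA_z^{-1/2}$. On the half-line where $A_z+tA_i\succ0$,
\[
V(z+te_i)=V(z)\prod_k(1+t\mu_k).
\]
A product of positive nondecreasing affine functions is convex and nondecreasing. This one tends to zero at the end of the half-line, so its extension by zero has the same properties.

\subsubsection{Hamming Terms}

We may assume $\rho=\one$, because for general weights we can use $V(\rho\circ z)$. For a nonzero polynomial $P\in\F[y_1,\ldots,y_d]$ and $u\in\F^d$, let $\deg_uP$ be the degree in $t$ of the formal polynomial $P(y+tu)$. This degree is additive under products. The linear form $\ell_i(y)=\inner{v_i}{y}$ has $\deg_u\ell_i=f_i(u)$. Define the vector space
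\[
L(z)=\{0\}\cup\{P\neq0:\deg_uP\le f_z(u)\text{ for all }u\in\F^d\},
\]
and put
\[
D(z)=\dim L(z),\qquad V(z)=\limsup_{k\to\infty}\frac{D(kz)}{k^d},
\]
where $k$ runs over the reals.

Taking $u=e_1,\ldots,e_d$ shows $D(z)\le(\norm z_1+1)^d$, so $V$ is finite. It is nondecreasing and satisfies (V2). If $V(z)>0$, then some $L(kz)$ is nonzero, so $f_z\ge0$. The $v_i$ span $\F^d$; say $v_1,\ldots,v_d$ is a basis. The products $\ell_1^{k_1}\cdots\ell_d^{k_d}$ with all $k_j\le k$ are linearly independent elements of $L(k\one)$. Hence $V(\one)\ge1$.

Convexity comes from the classical base-point-free pencil trick. By the definition of $L$,
\[
L(z)+\ell_iL(z)\subseteq L(z+e_i),\qquad L(z)\cap\ell_iL(z)\subseteq\ell_iL(z-e_i).
\]
Taking dimensions gives $2D(z)\le D(z+e_i)+D(z-e_i)$ for every $z\in\R^n$. So $j\mapsto D(z+je_i)$ is a convex sequence. Given $s,t>0$, let $j=\lceil ks\rceil$ and $j'=\lfloor kt\rfloor$. Convexity and then monotonicity give
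\[
D(kz)\le\frac{j'D(kz-je_i)+jD(kz+j'e_i)}{j+j'}
\le\frac{j'D\big(k(z-se_i)\big)+jD\big(k(z+te_i)\big)}{j+j'}.
\]
Dividing by $k^d$ and letting $k\to\infty$, we get $(s+t)V(z)\le tV(z-se_i)+sV(z+te_i)$. This proves (V1) and completes the proof of Proposition~\ref{p:three}.\qed

\subsection{Main Results}\label{ss:main}

Terms that are identically zero are discarded in both proofs below.

\Sparse*

\begin{proof}
Apply Proposition~\ref{p:sparse} to the volume of Proposition~\ref{p:three}. The positivity of the two volumes gives $f_w-\lambda_-f_\one\ge0$ and $\lambda_+f_\one-f_w\ge0$.
\end{proof}

\Round*

\begin{proof}
If $\inner cx=0$, take $S=\supp x$. Otherwise, scale so that $\norm c_\infty=1$, and let $\eta=\sqrt d/(\sqrt d+\sqrt{\inner cx})$. For each $\lambda\in(0,1)$, apply Propositions~\ref{p:round} and~\ref{p:three} to $\lambda x$. This gives a set $S$ with $f_{\one_S}\ge\lambda f_x$ and
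\[
c(S)\le\frac d\eta+\frac{\inner cx}{1-\eta}=\Big(\sqrt d+\sqrt{\inner cx}\Big)^2.
\]
There are finitely many sets, so one of them works for $\lambda$ arbitrarily close to $1$.
\end{proof}

\begin{remark}\label{r:minkowski}
\normalfont
Section~\ref{sss:norm} uses symmetry only in its last line. Let $K_1,\ldots,K_n\subseteq\R^d$ be arbitrary nonempty compact convex sets with sum $K$. Translate each to contain the origin, discard singletons, and restrict to their span. Then $\vol W(f_z)$ is still a volume; the second half of (V3) holds because $f_z(u)+f_z(-u)<0$ forces $W(f_z)=\emptyset$. Positivity of the volume now says that $f_z$ dominates a linear function.

Hence there is a weighted sum $\sum_iw_iK_i$ with at most $d/\eta^2$ summands that contains a translate of $(1-\eta)^2K$ and lies in a translate of $(1+\eta)^2K$. Likewise, some $S$ with the cost in Theorem~\ref{t:round} has $\sum_{i\in S}K_i$ containing a translate of $\sum_ix_iK_i$. For the limit $\lambda\uparrow1$, use that the sets $W(f_{\one_S-\lambda x})$ are nested and compact.
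\end{remark}

\subsection{A Bad Example for Squared Seminorms}

\begin{proposition}\label{p:bad}
For infinitely many $d$ there are seminorms $N_1,\ldots,N_n$ on $\R^d$ such that every $w\in\R^n_+$ with $\frac12\sum_iN_i^2\le\sum_iw_iN_i^2\le\frac32\sum_iN_i^2$ has $\Omega(d\log d)$ nonzero entries.
\end{proposition}

\begin{proof}
Let $d=q^2$ for a large prime $q$. There are $d^3$ polynomials of degree at most $5$ over $\F_q$, and the graphs of two of them share at most $5$ points. The normalized indicator vectors of these graphs are $d^3$ unit vectors in $\R^d$ whose squared inner products are at most $25/d$.

Let $k=\lfloor\log_2d\rfloor$, and let $[n]$ consist of $\lfloor d/1000\rfloor$ blocks of size $2k$. There are at most $d\cdot4^k\le d^3$ sets $T$ of size $k$ that lie inside a block. Assign distinct unit vectors $u_T$ from our family to them, and let $N_i(u)=\max_{T\ni i}|\inner{u_T}{u}|$. Then $N_i(u_T)^2$ equals $1$ for $i\in T$, and is at most $25/d$ otherwise. Since $25n/d\le k/20$,
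\[
k\le\sum_iN_i(u_T)^2\le1.05k.
\]
The upper bound on $w$ gives $w(T)\le2k$ for every $T$, so $\sum_iw_i\le2n$. If $|\supp w|\le n/2$, then some $T$ avoids the support. For this $T$, we have $\sum_iw_iN_i(u_T)^2\le50n/d\le k/10$, which contradicts the lower bound.
\end{proof}

\section{Sparsifying \texorpdfstring{$\ell_p$}{lp} Terms}\label{s:lp}

In this section we prove Theorem~\ref{t:lp}. Let $f_i(u)=|\inner{v_i}{u}|^p$, and define
\[
\cK=\{z\in\R^n:f_z\ge0\},\qquad
\cQ=\{s\in\R^n:|f_s|\le f_\one\},\qquad
\Delta=\frac{80d}{p^2}.
\]
The set $\cK$ is a closed convex cone containing $\R^n_+$. We show in Section~\ref{ss:angle} that it has large Gaussian measure. In Section~\ref{ss:symm} we deduce a bound for the symmetric set $\cQ$, and in Section~\ref{ss:lpmain} we apply partial coloring.

\subsection{A Gaussian Combination Is Often Nonnegative}\label{ss:angle}

\begin{lemma}\label{l:angle}
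For all $v_1,\ldots,v_n\in\R^d$, we have $\gamma_n(\cK)\ge e^{-\Delta}$.
\end{lemma}

\begin{proof}
We may assume that the $v_i$ are nonzero and span $\R^d$.

\medskip
{\bf Change of basis.}
We use Lewis's position for the exponent $2p$. The function $\frac1{2p}\sum_i\norm{Tv_i}^{2p}-\log|\det T|$ tends to infinity as $\norm T\to\infty$, and also as $T$ approaches a singular matrix. So it has an invertible minimizer $T$. Put $\alpha_i=\norm{Tv_i}^p$ and $a_i=Tv_i/\norm{Tv_i}$. Stationarity gives
\begin{equation}\label{e:iso}
\sum_i\alpha_i^2a_ia_i^\top=I,\qquad\text{and hence}\qquad\norm\alpha^2=d .
\end{equation}
After a linear change of the variable $u$, which does not affect $\cK$, we have $f_i(u)=\alpha_i|\inner{a_i}{u}|^p$.

\medskip
{\bf The random potential.}
Let $\xi,\xi'\in\R^n$ be independent standard Gaussian vectors, and let $\phi(t)=\log(1+t^2)$. For $y\in\R^d$, define
\[
G_i(y)=\xi_i\cos\inner{a_i}{y}+\xi_i'\sin\inner{a_i}{y},\qquad
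G_i'(y)=-\xi_i\sin\inner{a_i}{y}+\xi_i'\cos\inner{a_i}{y},
\]
\[
\Psi(y)=\sum_i\alpha_i^2\phi(\inner{a_i}{y}),\qquad H(y)=\Psi(y)-\inner\alpha{G(y)} .
\]
Since $\Psi\to\infty$ at infinity and $G$ is bounded, $H$ has a global minimizer. We claim that
\begin{equation}\label{e:min}
G(y)+\beta\alpha\in\cK\quad\text{at every global minimizer }y,\qquad\text{where }\beta=2\Gamma(p)\le\frac4p .
\end{equation}

To prove this, note that $G_i(y+u)+G_i(y-u)=2\cos\inner{a_i}{u}\,G_i(y)$. Also $\phi(s+t)+\phi(s-t)\le2\phi(s)+2\phi(t)$, because
\[
\big(1+(s+t)^2\big)\big(1+(s-t)^2\big)\le(1+s^2+t^2)^2\le(1+s^2)^2(1+t^2)^2 .
\]
So $H(y+u)+H(y-u)-2H(y)\ge0$ implies
\begin{equation}\label{e:second}
\sum_i\Big(\alpha_i^2\phi(\inner{a_i}{u})+\alpha_iG_i(y)\big(1-\cos\inner{a_i}{u}\big)\Big)\ge0\qquad\text{for all }u .
\end{equation}
Since $0<p<2$, we have $\int_0^\infty(1-\cos\lambda t)\lambda^{-1-p}d\lambda=c_p|t|^p$ with $0<c_p<\infty$. Differentiating in $t$ verifies the identity $\phi(t)=2\int_0^\infty(1-\cos st)e^{-s}\frac{ds}s$. It follows that $\int_0^\infty\phi(\lambda t)\lambda^{-1-p}d\lambda=\beta c_p|t|^p$. Replacing $u$ by $\lambda u$ in \eqref{e:second} and integrating against $\lambda^{-1-p}d\lambda$ proves \eqref{e:min}.

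\medskip
{\bf Moving the origin to the minimizer.}
This step is a Kac--Rice computation, which we carry out directly. Let $B$ be the $n\times d$ matrix with rows $\alpha_ia_i^\top$. Then $B^\top B=I$ by \eqref{e:iso}, and
\[
\nabla H(y)=\nabla\Psi(y)-B^\top G'(y),\qquad\nabla^2H(y)=M(y,G(y)),
\]
where $M(y,g)=\nabla^2\Psi(y)+\sum_i\alpha_ig_ia_ia_i^\top$. For fixed $y$, the map $(\xi,\xi')\mapsto(G(y),G'(y))$ is a rotation of $\R^{2n}$. Let $R_y$ be its inverse, and define the smooth map
\[
F:\R^d\times\R^n\times\ker B^\top\to\R^{2n},\qquad F(y,g,r)=R_y\big(g,\ B\nabla\Psi(y)+r\big).
\]
For fixed $y$, its values are exactly the pairs $(\xi,\xi')$ for which $y$ is a critical point of $H$.

We compute the Jacobian of $F$. Write $g'=B\nabla\Psi(y)+r$. The differential $R_y^{-1}dF$ has the two blocks of coordinates
\[
\big(dg_i-g_i'\inner{a_i}{dy}\big)_{i}\qquad\text{and}\qquad\big(dg_i'+g_i\inner{a_i}{dy}\big)_{i}.
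\]
The first block is $dg$ plus terms in $dy$. The projection of the second block onto $\ker B^\top$ is $dr$ plus terms in $dy$. Its image under $B^\top$ is $M(y,g)\,dy$. So the differential is block triangular in orthonormal coordinates, and the Jacobian is $|\det M(y,g)|$.

With probability $\frac12$ we have $H(0)=-\inner\alpha\xi\le0$. In that case any global minimizer has $H(y)\le0$, and by \eqref{e:min} the pair $(\xi,\xi')$ lies in $F(\cD\times\ker B^\top)$, where
\[
\cD=\big\{(y,g):\ g+\beta\alpha\in\cK,\ \ M(y,g)\succeq0,\ \ \Psi(y)\le\inner\alpha g\big\}.
\]
We bound the Gaussian measure of this image by the area formula. Using $\norm{F(y,g,r)}^2\ge\norm g^2+\norm r^2$ and integrating out $r$, we obtain
\begin{equation}\label{e:area}
\frac12\le(2\pi)^{-d/2}\iint_{\cD}\det M(y,g)\,dy\,d\gamma_n(g).
\end{equation}

Since $\phi''\le2$, we have $\tr M(y,g)\le2d+\inner\alpha g$. So on $\cD$ the AM-GM inequality gives $\det M(y,g)\le2^de^{\inner\alpha g/2}$. Lemma~\ref{l:BL} with $\psi(t)=1/(1+t^2)$ gives $\int e^{-\Psi}\le\pi^d$. Hence the set $\{y:\Psi(y)\le\inner\alpha g\}$ has volume at most $\pi^de^{\inner\alpha g}$. Let $q=\Pr[g+\beta\alpha\in\cK]$. By \eqref{e:area} and Cauchy--Schwarz,
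\[
\frac12\le(2\pi)^{d/2}\,\E\Big[\one[g+\beta\alpha\in\cK]\,e^{3\inner\alpha g/2}\Big]\le(2\pi)^{d/2}e^{9d/4}\sqrt q .
\]
Thus $q\ge e^{-8d}$.

\medskip
{\bf Removing the shift.}
By Cauchy--Schwarz once more,
\[
q=\E\Big[\one[g\in\cK]\,e^{\beta\inner\alpha g-\beta^2d/2}\Big]\le\sqrt{\gamma_n(\cK)}\;e^{\beta^2d/2}.
\]
So $\gamma_n(\cK)\ge e^{-(16+\beta^2)d}\ge e^{-\Delta}$.
\end{proof}

\subsection{Symmetrization}\label{ss:symm}

Following Milman and Pajor~\cite{MP00}, we intersect a convex set with its reflection in its barycenter. The variances of the coordinates are first adjusted so that the barycenter has no large entry.

\begin{lemma}\label{l:symm}
Suppose $n\ge\Delta$, and let $R=\sqrt{n/(4\Delta)}$. There is $J\subseteq[n]$ with $|J|\ge n/2$ such that $\frac2R\cQ\cap\R^J$ has standard Gaussian measure at least $e^{-3n}$ in $\R^J$.
\end{lemma}

\begin{proof}
For $\omega\in[0,R]^n$, let
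\[
\cA_\omega=\{g:\one+\omega\circ g\in\cK\},\qquad\mu(\omega)=\E[g\mid g\in\cA_\omega].
\]
The set $\cA_\omega$ is convex and contains $\{g:\omega\circ g\in\cK\}$. Lemma~\ref{l:angle}, applied to the vectors $\omega_i^{1/p}v_i$, gives $\gamma_n(\cA_\omega)\ge e^{-\Delta}$. By Jensen's inequality, $\mu=\mu(\omega)$ satisfies
\[
e^{\norm\mu^2}\le\E\big[e^{\inner\mu g}\mid g\in\cA_\omega\big]\le e^{\Delta+\norm\mu^2/2},
\]
so $\norm\mu^2\le2\Delta$.

The map $\omega\mapsto\mu(\omega)$ is continuous. Indeed, $\cA_\omega=\{g:\nu(\omega\circ g)\le1\}$, where $\nu(z)=\min\{t\ge0:t\one+z\in\cK\}$ is continuous and positively homogeneous. The set $\{g:\nu(\omega\circ g)=1\}$ meets each ray at most once, so it is null, and dominated convergence applies.

By Brouwer's theorem there is $\omega\in[0,R]^n$ with $\omega_i=1/\max\{1/R,\mu_i(\omega)\}$ for all $i$. Fix this $\omega$, and write $\cA=\cA_\omega$ and $\mu=\mu(\omega)$. Then $\omega\circ\mu\le\one$. Let $J=\{i:\omega_i=R\}$. Every $i\notin J$ has $\mu_i>1/R$, so there are at most $2\Delta R^2=n/2$ such indices.

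Let $\cB=\{s:\mu\pm s\in\cA\}$. If $s\in\cB$, then $\one+\omega\circ\mu\pm\omega\circ s\in\cK$. Adding the nonnegative vector $\one-\omega\circ\mu$ shows that $\omega\circ s\in2\cQ$.

To bound $\gamma_n(\cB)$, let $Y,Y'$ be independent Gaussian vectors conditioned on $\cA$. By (G2) and (G3), the density of $(Y+Y')/2$ at $\mu$ is at least $(\pi e)^{-n/2}$. This density equals
\[
\frac{2^n}{(2\pi)^n\gamma_n(\cA)^2}\int_\cB e^{-\norm\mu^2-\norm s^2}ds\ \le\ 2^n(2\pi)^{-n/2}e^{2\Delta}\gamma_n(\cB).
\]
Hence $\Pr[\omega\circ g\in2\cQ]\ge\gamma_n(\cB)\ge(2e)^{-n/2}e^{-2\Delta}\ge e^{-3n}$. By (G1), the same bound holds with $R\one_J$ in place of $\omega$.
\end{proof}

\subsection{Main Results}\label{ss:lpmain}

\Lp*

\begin{proof}
Suppose $n\ge\Delta$. By Lemma~\ref{l:symm} and Theorem~\ref{t:partial}, there is $s\in[-1,1]^n$ with at least $n/4$ entries equal to $\pm1$ and
\[
|f_s|\le\frac{2C_0}{R}f_\one=4C_0\sqrt{\Delta/n}\;f_\one .
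\]
After possibly negating $s$, at least $n/8$ entries equal $-1$. So the weights $\one+s$ leave at most $7n/8$ terms, at relative error $4C_0\sqrt{\Delta/n}$.

Absorb the weights into the vectors, and repeat while more than $N=C_1\Delta/\eps^2$ terms remain. The relative errors are dominated by a geometric series with sum $4C_0\sqrt{\Delta/N}/(1-\sqrt{7/8})$. This is at most $\eps/2$ for a large absolute constant $C_1$. The final sum therefore lies between $(1-\eps/2)f_\one$ and $e^{\eps/2}f_\one\le(1+\eps)f_\one$.
\end{proof}

\Embed*

\begin{proof}
Approximate a basis of the subspace by simple functions. For any $\delta>0$, this approximates the $p$-th power of the norm within a factor $1+\delta$ by a finite sum of $\ell_p$ terms. A weighted sum of $N$ such terms defines a linear map into $\ell_p^N$. So the first statement follows from Theorem~\ref{t:lp}.

For the second, apply Theorem~\ref{t:sparse} with $\sqrt{d/(b+1)}<\eta<\sqrt{d/b}$. At most $b$ terms remain. The distortion is at most $(1+\delta)\big(\frac{1+\eta}{1-\eta}\big)^2$, which is below the stated bound when $\delta$ is small.
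\end{proof}

\section{Combinatorial Algorithms}\label{s:comb}

In this section we prove Theorems~\ref{t:E} and~\ref{t:A}. We assume $n>b$, since otherwise we can take all the vectors. In both algorithms the objective contains a determinant, and this is what removes the dependence on the condition number.

\subsection{Local Search for E-Design}

The algorithm runs the search of Proposition~\ref{p:round} with the target $\lambda I$. It does not need to know which fractional solution dominates that target. Let
\[
\eta=\sqrt{\frac d{b+1}},\qquad\zeta=\frac1{3b},\qquad\Lambda=\lambda_{\min}(Z_{[n]}).
\]

\begin{framed}
\noindent{\bf Add-or-Drop Algorithm for E-Design}
\begin{enumerate}
\setlength\itemsep{0pt}
\item Choose a rational $\lambda\in[\Lambda/(1+\zeta),\Lambda)$.
\item Set $S\gets[n]$. Below, $\tau_i=v_i^\top(Z_S-\lambda I)^{-1}v_i$ for the current set $S$.
\item As long as one of the following moves is available, make it:
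\begin{enumerate}
\item drop an $i\in S$ with $\tau_i<\eta$;
\item add a $j\notin S$ with $\tau_j>(1+\zeta)\frac\eta{1-\eta}$.
\end{enumerate}
\item If $|S|\le b$, return $S$. Otherwise set $\lambda\gets\lambda/(1+\zeta)$ and go to Step 2.
\end{enumerate}
\end{framed}

\begin{lemma}[Progress]\label{l:progressE}
Step 3 maintains $Z_S\succ\lambda I$ and stops after $O(nb\log(b+1))$ moves.
\end{lemma}

\begin{proof}
Both moves preserve positive definiteness, as $\eta<1$. A drop multiplies $\det(Z_S-\lambda I)$ by more than $1-\eta$. An addition multiplies it by more than $\frac{1+\zeta\eta}{1-\eta}$. The determinant never exceeds its initial value, and there are at most $n$ more drops than additions. So after $m$ additions, $(1-\eta)^n(1+\zeta\eta)^m\le1$. The bound follows because $\frac1\eta\log\frac1{1-\eta}=O(\log(b+1))$.
\end{proof}

\begin{proposition}\label{p:E}
If some fractional solution $X$ has $\lambda\le(1+\zeta)(1-\eta)^2\lambda_{\min}(X)$, then Step 3 ends with $|S|\le b$.
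\end{proposition}

\begin{proof}
Let $\theta=(1+\zeta)(1-\eta)^2$, which is less than $1$ because $\zeta\le\eta$. Let $M=(Z_S-\lambda I)^{-1}$ at the end of Step 3. Since $\lambda I\preceq\theta X$ and no move is available,
\[
d=\inner{Z_S-\lambda I}{M}\ge\sum_{i\in S}(1-\theta x_i)\tau_i-\sum_{j\notin S}\theta x_j\tau_j\ge\eta|S|-\frac{(1+\zeta)\eta}{1-\eta}\,\theta b .
\]
Now $d/\eta=\eta(b+1)$ and $(1+\zeta)^2b<b+1$. Therefore
\[
|S|\le\eta(b+1)+(1-\eta)(1+\zeta)^2b<b+1.\qedhere
\]
\end{proof}

\CombE*

\begin{proof}
The first target is at least $\Lambda/(1+\zeta)\ge(1-\eta)^2\lambda_{\min}(X)$. By Proposition~\ref{p:E}, a target is lowered only if it exceeds $(1+\zeta)(1-\eta)^2\lambda_{\min}(X)$. So every target is at least $(1-\eta)^2\lambda_{\min}(X)$, and the guarantee follows from $Z_S\succ\lambda I$.

Taking $x=\frac bn\one$ and using $1-\eta\ge\frac1{2(b+1)}$ shows that only $O(b\log n)$ targets are tried. Together with Lemma~\ref{l:progressE}, this gives a polynomial running time.
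\end{proof}

\subsection{Local Search for A-Design}

Fedorov's method on $\tr(Z_S^{-1})$ alone has arbitrarily bad local optima~\cite{MSTX19}. We add a determinant term to the objective. Let $\beta=\frac b2-2d-1>0$, and for $Z_S\succ0$ let
\[
\Phi(S)=\log\det Z_S-\beta\log\tr(Z_S^{-1}).
\]

\begin{framed}
\noindent{\bf Exchange Algorithm for A-Design}
\begin{enumerate}
\setlength\itemsep{0pt}
\item Start from any $S$ with $|S|=b$ and $Z_S\succ0$.
\item While exchanging some $i\in S$ for some $j\notin S$ keeps $Z_S\succ0$ and multiplies $e^{2\Phi}$ by more than $1+\frac2b$, make the exchange.
\item Return $S$.
\end{enumerate}
\end{framed}

The number $e^{2\Phi}$ is rational, and Cramer's rule bounds $|\Phi|$ by a polynomial in the input size. So the algorithm runs in polynomial time. At the end, no exchange increases $\Phi$ by more than $1/b$.

Let $S$ be the output and $Z=Z_S$. Define
\[
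\ell_i=v_i^\top Z^{-1}v_i,\qquad q_i=\beta\,\frac{v_i^\top Z^{-2}v_i}{\tr(Z^{-1})},\qquad
\theta=\min_{i\in S:\ \ell_i<1/2}\ \frac{\ell_i+q_i}{1-2\ell_i}.
\]
Note that $\sum_{i\in S}\ell_i=d$ and $\sum_{i\in S}q_i=\beta$. The minimum is over a nonempty set because $b>2d$.

\begin{lemma}[Loss]\label{l:lossA}
We have $\theta\le\frac12-\frac1b$, and $q_i\ge\theta-2\ell_i$ for every $i\in S$.
\end{lemma}

\begin{proof}
The inequality $\ell_i+q_i\ge\theta(1-2\ell_i)$ holds for every $i\in S$, trivially so if $\ell_i\ge\frac12$. Summing it gives
\[
\theta\le\frac{d+\beta}{b-2d}=\frac12-\frac1{b-2d}.
\]
Rearranging it gives $q_i\ge\theta-(1+2\theta)\ell_i\ge\theta-2\ell_i$.
\end{proof}

\begin{lemma}[Gain]\label{l:gainA}
For every $j\notin S$, we have $q_j\le\theta+\frac1b$.
\end{lemma}

\begin{proof}
Let $i$ attain the minimum in the definition of $\theta$, and exchange it for $j$. By Lemma~\ref{l:ranktwo} and $\log(1+t)\le t$, the objective increases by at least
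\[
\log(1+\ell_j)+\frac{q_j}{1+2\ell_j}+\log(1-\ell_i)-\frac{q_i}{1-2\ell_i}\ \ge\ \frac{\ell_j+q_j}{1+2\ell_j}-\theta .
\]
Here we used $\log(1+\ell_j)\ge\frac{\ell_j}{1+2\ell_j}$ and $\log(1-\ell_i)\ge-\frac{\ell_i}{1-2\ell_i}$. The increase is at most $1/b$, and $\theta+\frac1b\le\frac12$. Hence
\[
\ell_j+q_j\le\Big(\theta+\frac1b\Big)(1+2\ell_j)\le\theta+\frac1b+\ell_j.\qedhere
\]
\end{proof}

\CombA*

\begin{proof}
Let $m=\sum_{i\in S}(1-x_i)$, so that $\sum_{j\notin S}x_j\le m\le b$. By Lemmas~\ref{l:lossA} and~\ref{l:gainA},
\[
\sum_{j=1}^nx_jq_j-\beta=\sum_{j\notin S}x_jq_j-\sum_{i\in S}(1-x_i)q_i\le\Big(\theta+\frac1b\Big)m-\theta m+2d\le2d+1 .
\]
Cauchy--Schwarz gives $\tr(Z^{-1})^2=\inner{X^{-1/2}}{X^{1/2}Z^{-1}}^2\le\tr(X^{-1})\inner X{Z^{-2}}$. Therefore
\[
\frac{\tr(Z^{-1})}{\tr(X^{-1})}\le\frac{\inner X{Z^{-2}}}{\tr(Z^{-1})}=\frac1\beta\sum_{j=1}^nx_jq_j\le\frac{\beta+2d+1}\beta=\frac b{b-4d-2}.\qedhere
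\]
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AZLSW21} Z.~Allen-Zhu, Y.~Li, A.~Singh, and Y.~Wang. Near-optimal discrete optimization for experimental design: a regret minimization approach. \emph{Math. Program.} 186, 2021.

\bibitem{And55} T.~W. Anderson. The integral of a symmetric unimodal function over a symmetric convex set and some probability inequalities. \emph{Proc. Amer. Math. Soc.} 6, 1955.

\bibitem{ACK16} A.~Andoni, J.~Chen, R.~Krauthgamer, B.~Qin, D.~Woodruff, and Q.~Zhang. On sketching quadratic forms. In \emph{ITCS}, 2016.

\bibitem{Bal89} K.~Ball. Volumes of sections of cubes and related problems. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1376, 1989.

\bibitem{BKMT26} A.~Basu, P.~K. Kothari, R.~Meka, and S.~Tudose. Optimal sparsifiers for abelian Cayley graphs. arXiv:2607.08261, 2026.

\bibitem{BSS12} J.~Batson, D.~A. Spielman, and N.~Srivastava. Twice-Ramanujan sparsifiers. \emph{SIAM J. Comput.} 41, 2012.

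\bibitem{BLM89} J.~Bourgain, J.~Lindenstrauss, and V.~Milman. Approximation of zonoids by zonotopes. \emph{Acta Math.} 162, 1989.

\bibitem{BL76} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.} 22, 1976.

\bibitem{CHS16} M.~K. de Carli Silva, N.~J.~A. Harvey, and C.~M. Sato. Sparse sums of positive semidefinite matrices. \emph{ACM Trans. Algorithms} 12, 2016.

\bibitem{CKN20} Y.~Chen, S.~Khanna, and A.~Nagda. Near-linear size hypergraph cut sparsifiers. In \emph{FOCS}, 2020.

\bibitem{Fed72} V.~V. Fedorov. \emph{Theory of Optimal Experiments}. Academic Press, 1972.

\bibitem{JLLS23} A.~Jambulapati, J.~R. Lee, Y.~P. Liu, and A.~Sidford. Sparsifying sums of norms. In \emph{FOCS}, 2023.

\bibitem{JS03} W.~B. Johnson and G.~Schechtman. Very tight embeddings of subspaces of $L_p$, $1\le p<2$, into $\ell_p^n$. \emph{Geom. Funct. Anal.} 13, 2003.

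\bibitem{Kas77} B.~S. Kashin. Diameters of some finite-dimensional sets and classes of smooth functions. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 41, 1977.

\bibitem{KPS24} S.~Khanna, A.~Putterman, and M.~Sudan. Code sparsification and its applications. In \emph{SODA}, 2024.

\bibitem{LWZ24} L.~C. Lau, R.~Wang, and H.~Zhou. Experimental design using interlacing polynomials. arXiv:2410.11390, 2024.

\bibitem{LZ20a} L.~C. Lau and H.~Zhou. A spectral approach to network design. In \emph{STOC}, 2020.

\bibitem{LZ20b} L.~C. Lau and H.~Zhou. A local search framework for experimental design. arXiv preprint, October 2020.

\bibitem{MSTX19} V.~Madan, M.~Singh, U.~Tantipongpipat, and W.~Xie. Combinatorial algorithms for optimal design. In \emph{COLT}, 2019.

\bibitem{MP00} V.~D. Milman and A.~Pajor. Entropy and asymptotic geometry of non-symmetric convex bodies. \emph{Adv. Math.} 152, 2000.

\bibitem{NST19} A.~Nikolov, M.~Singh, and U.~Tantipongpipat. Proportional volume sampling and approximation algorithms for A-optimal design. In \emph{SODA}, 2019.

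\bibitem{RR23} V.~Reis and T.~Rothvoss. Vector balancing in Lebesgue spaces. \emph{Random Structures Algorithms} 62, 2023.

\bibitem{RR26} V.~Reis and T.~Rothvoss. Linear-size $\ell_1$ sparsifiers. Preprint, 2026.

\bibitem{Sau25} J.~Saunderson. Sparsification of sums with respect to convex cones. Preprint, 2025.

\bibitem{SZ01} G.~Schechtman and A.~Zvavitch. Embedding subspaces of $L_p$ into $\ell_p^N$, $0<p<1$. \emph{Math. Nachr.} 227, 2001.

\bibitem{Sch14} R.~Schneider. \emph{Convex Bodies: The Brunn--Minkowski Theory}, second edition. Cambridge University Press, 2014.

\bibitem{Tal90} M.~Talagrand. Embedding subspaces of $L_1$ into $\ell_1^N$. \emph{Proc. Amer. Math. Soc.} 108, 1990.

\bibitem{Tal95} M.~Talagrand. Embedding subspaces of $L_p$ in $\ell_p^N$. In \emph{Geometric Aspects of Functional Analysis}, Oper. Theory Adv. Appl. 77, 1995.

\end{thebibliography}

\end{document}
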